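\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem*{maincorollary*}{Main Corollary}
\newtheorem*{corollary*}{Corollary}
\newtheorem*{remark*}{Remark}

\def\co{\colon\thinspace}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sk}{\mathfrak{c}}
\newcommand{\msh}{\mu\mathrm{sh}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}

\title[Exact Lagrangians in ADE Milnor fibres]{Twisted coefficients and exact
Lagrangians in the Milnor fibres of simple singularities}
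\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $M$ be the Milnor fibre of a simple singularity, of complex dimension
$n\geq 3$. We prove that every closed connected exact Lagrangian $L\subset M$
is a homotopy sphere. Nothing is assumed about the orientability, the
fundamental group or the Maslov class of $L$. Together with theorems of Ritter
and Keating, this characterizes the simple singularities in every dimension
$n\geq 2$.

We twist the category of microsheaves on $M$ by a class in $H^n(M)$, using
periodic coefficients of characteristic two. The twisted category vanishes
unless the class annihilates a root, and for a generic class annihilating a
root it becomes the category of local systems on a single sphere. A twist which
is trivial on $L$ then forces the topology of $L$.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\co(\C^{n+1},0)\to(\C,0)$ be an isolated hypersurface singularity, and let
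$(M^{2n},d\theta)$ be its Milnor fibre, completed to a Liouville manifold. A
closed Lagrangian $L\subset M$ is \emph{exact} if $\theta|_L$ is exact.
Lagrangians will be connected unless we say otherwise. For $n\geq 2$ the
vanishing cycles of $f$ are exact Lagrangian spheres, and the problem is to
decide when $M$ contains exact Lagrangians of any other shape.

If $f$ is not simple, Keating \cite{Keating} constructs an exact
$S^1\times S^{n-1}$ in $M$. If $f$ is simple, meaning of type $A$, $D$ or $E$,
and $n=2$, then Ritter \cite{Ritter2} proves that only spheres occur. We treat
the remaining case. Recall that for a simple singularity $H_n(M;\Z_2)$ is the
reduction modulo $2$ of the corresponding root lattice.

\begin{maintheorem*}
Let $M$ be the Milnor fibre of a simple singularity, of complex dimension
$n\geq 3$. Then every closed exact Lagrangian $L\subset M$ is homotopy
equivalent to $S^n$. Its class in $H_n(M;\Z_2)$ is the reduction of a root, and
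in particular it is non-zero.
\end{maintheorem*}

\begin{maincorollary*}
An isolated hypersurface singularity of complex dimension $n\geq 2$ is simple if
and only if every closed exact Lagrangian in its Milnor fibre is a homotopy
sphere.
\end{maincorollary*}

The method also controls intersections.

\begin{corollary*}
In the setting of the Main Theorem, two closed exact Lagrangians with the same
class in $H_n(M;\Z_2)$ must intersect. Pairwise disjoint closed exact
Lagrangians determine mutually orthogonal roots, so their number is at most the
Milnor number.
\end{corollary*}

For the $A_1$ singularity $M=T^*S^n$, and the Main Theorem is due to Abouzaid
\cite{Abouzaid2} and Kragh \cite{Kragh}. To our knowledge this was the only case
known for $n\geq 3$. Abouzaid and Smith \cite{Abouzaid-Smith} treat $A_2$ under
the assumption that the Maslov class vanishes. Seidel \cite{Seidel} restricts
the homology classes and the intersections of Lagrangian rational homology
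spheres in type $A$ for odd $n$. Li \cite{Li} excludes orientable exact
Lagrangians of non-positive curvature from a family of hypersurfaces which
includes type $A$. There are also algebraic classifications of objects without
negative self-extensions \cite{IUU,BDL,Hara-Wemyss}, and a recent study of
proper modules for general plumbings \cite{JKL}. These need a $\Z$-grading, so
they do not apply to a Lagrangian until its Maslov class is known to vanish. We
make no claim about the smooth structure or the isotopy class of $L$.

Our starting point is the idea of Ritter \cite{Ritter1,Ritter2}. One twists the
coefficients so that an invariant of the ambient manifold vanishes, while the
twist is trivial on $L$. Functoriality then obstructs the embedding. Ritter
twists symplectic cohomology by the transgression of a class in $H^2(M)$. For
$n\geq 3$ there is no such class, so we use $H^n(M)$ and give the Novikov
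variable a non-zero degree, as one does for bulk deformations (compare
\cite{Siegel}). The role of Viterbo functoriality is played by a theorem of
Nadler and Shende \cite{Nadler-Shende}.

Let $k$ be an algebraic closure of $\Z_2$ and let $K=k[v,v^{-1}]$, with $v$ of
degree one. Each $\lambda\in H^n(M;k)$ defines a $K$-linear category
$\mathcal{S}_\lambda$ of twisted microsheaves. If $\lambda[L]=0$, the local
systems on $L$ embed fully faithfully,
$$
\Loc(L;K)\hookrightarrow \mathcal{S}_\lambda .
$$
The Maslov class does not interfere, because $K$ is periodic. We show that
$\mathcal{S}_\lambda=0$ unless $\lambda$ annihilates a root. As in Ritter's
argument, this forces $[L]$ to be a root modulo $2$.

The new step is to study a twist for which the category does \emph{not} vanish.
If $\lambda$ is generic among the classes annihilating $[L]$, then all of $M$
except one sphere becomes invisible, and the embedding reads
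$$
\Loc(L;K)\hookrightarrow \Loc(S^n;K)\simeq \Mod\,K[t].
$$
The structure theory of modules over $k[t]$ now shows that $L$ is a
$\Z_2$-homology sphere with finite fundamental group. At this point $L$ is
graded and spin, and a tilting argument of Hara and Wemyss \cite{Hara-Wemyss}
finishes the proof.

The paper is organized as follows. Section \ref{SectionTwisted} sets up the
twisted categories and the embedding of local systems. Section
\ref{SectionVanishing} proves the vanishing theorem. In section
\ref{SectionModTwo} we determine the homology of $L$ modulo $2$ and show that
$\pi_1(L)$ is finite. Section \ref{SectionGraded} contains the tilting argument.
The Main Theorem is proved in section \ref{SectionProofMain} and the corollaries
in section \ref{SectionProofCorollaries}.

\section{Microsheaves with twisted coefficients}\label{SectionTwisted}

\subsection{Plumbing setup}
Fix $n\geq 3$ and a Dynkin diagram $Q$ of type $A$, $D$ or $E$, with vertex set
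$I=\{1,\ldots,r\}$ and with any orientation of the edges. The completed Milnor
fibre of the corresponding singularity is exact symplectomorphic to the plumbing
of copies of $T^*S^n$ along $Q$ (see \cite[\S 3]{Lekili-Ueda}). From now on $M$
denotes this plumbing. We use the standard Weinstein structure, whose skeleton
is the union of the zero sections,
$$
\sk=S_1\cup\cdots\cup S_r .
$$
It has one double point for each edge of $Q$. Near a double point, $(M,\sk)$ is
modelled on $(\C^n,\R^n\cup i\R^n)$ with the radial Liouville form. Since $Q$ is
a tree, $M$ is homotopy equivalent to a wedge of $r$ spheres of dimension $n$.

\subsection{Roots modulo two}
Let $\Z^I$ be the root lattice, with simple roots $\varepsilon_i$ and Cartan
form $(\cdot,\cdot)$. Identify $H_n(M;\Z_2)$ with $\Z_2^I$ by sending $[S_i]$ to
the reduction of $\varepsilon_i$. The intersection form is then the reduction of
the Cartan form.

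\begin{lemma}\label{LemmaRoots}
No root vanishes modulo $2$, and two roots which agree modulo $2$ are equal up
to sign. If $\ell\in H_n(M;\Z_2)$ is the reduction of a root, then some exact
symplectomorphism of $M$ sends $\ell$ to $[S_1]$.
\end{lemma}

\begin{proof}
The lattice is even and positive definite, so a non-zero element of $2\Z^I$ has
square at least $8$. Roots have square $2$. For roots $\alpha,\beta$ we have
$(\alpha-\beta,\alpha-\beta)\leq 8$, with equality only if $\alpha=-\beta$. This
proves the first sentence.

By the Picard--Lefschetz formula, the Dehn twist in $S_i$ acts on $H_n(M;\Z_2)$
as the reduction of the reflection in $\varepsilon_i$. These reflections
generate the Weyl group, which is transitive on the roots. Dehn twists are exact
because $H^1(M;\R)=0$.
\end{proof}

\subsection{Microsheaves}\label{SubsectionMicrosheaves}
We recall what we need from Nadler and Shende \cite{Nadler-Shende}. See also
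\cite{CKNS} for Maslov data and \cite{Kashiwara-Schapira} for the local theory.
All categories are derived, and \emph{no finiteness condition is imposed on
stalks}.

For a commutative dg algebra $K$ over $\Z_2$, let $\Pic(K)$ be the space of
invertible $K$-modules. Let $\Loc(Y;K)$ be the category of local systems of
$K$-modules on $Y$. For connected $Y$ these are the modules over
$C_*(\Omega Y;K)$. The space $\Pic(\Z_2)$ is the discrete group $\Z$ of shifts,
so $B\Pic(\Z_2)\simeq S^1$.

A Maslov datum on $M$ is a null-homotopy of a certain canonical map
$M\to B^2\Pic(K)$. Over $\Z_2$ there is one, since $H^2(M;\Z)=0$, and we fix it.
It induces one over $K$, which can then be modified by any map
$\tau\co M\to B\Pic(K)$. The modified datum determines a sheaf $\msh^\tau$ of
$K$-linear stable categories on the contactization $M\times\R$. Write
$\msh^\tau_\Lambda$ for the subsheaf of objects supported on a closed set
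$\Lambda$. It has the following properties.

\begin{enumerate}
\item[(M1)] In a contact chart it is the usual sheaf of microsheaves. In
particular, for a closed conic Lagrangian $\Lambda\subset T^*\R^n$, its sections
over $\Lambda\times\{0\}$ are the sheaves on $\R^n$ with microsupport in
$\Lambda$.

\item[(M2)] A trivialization of $\tau$ over an open set identifies $\msh^\tau$
with the untwisted sheaf there. Two trivializations differ by an invertible
local system $\mathcal{E}$, and the two identifications differ by tensoring with
$\mathcal{E}$.

\item[(M3)] On a smooth Legendrian $\Lambda$, the sheaf $\msh^\tau_\Lambda$ is a
twisted form of the sheaf of local systems. The twisting
$\Lambda\to B\Pic(K)$ is the sum of $\tau|_\Lambda$ and a map which factors
through $B\Pic(\Z_2)$.
\end{enumerate}

We identify the skeleton and any exact Lagrangian with their Legendrian lifts.

\begin{theorem*}[Nadler--Shende \cite{Nadler-Shende}]
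Let $L$ be a closed exact Lagrangian, not necessarily connected, in a Weinstein
manifold with skeleton $\sk$. For any Maslov datum there is an exact, $K$-linear,
fully faithful functor $\msh_L(L)\to\msh_{\sk}(\sk)$.
\end{theorem*}

\subsection{Periodic coefficients and twists}
From now on $k$ is an algebraic closure of $\Z_2$, and
$$
K=k[v,v^{-1}],
$$
with $v$ in homological degree $1$ and zero differential. This algebra is
commutative because the characteristic is $2$. Periodic coefficients are used in
a similar way in \cite{Guillermou}. Multiplication by $v$ identifies all the
homology groups of a $K$-module $X$, and we write $H(X)=H_0(X)$. So $X\simeq 0$
if and only if $H(X)=0$. We use powers of $v$ to regard maps of any degree as
maps of degree zero.

Since $n\geq 3$,
$$
\pi_n B\Pic(K)=\pi_{n-2}\,GL_1(K)=k\cdot v^{n-2}.
$$
Let $\lambda\co H_n(M;\Z_2)\to k$ be an additive map, and put
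$\lambda_i=\lambda[S_i]$. As $M$ is a wedge of spheres up to homotopy, there is
a map $\tau_\lambda\co M\to B\Pic(K)$ whose class on $S_i$ is
$\lambda_i v^{n-2}$. Define
$$
\mathcal{S}_\lambda=\msh^{\tau_\lambda}_{\sk}(\sk).
$$
For $\alpha\in\Z^I$ we write $\lambda(\alpha)$ for the value of $\lambda$ on the
reduction of $\alpha$.

\subsection{Twisted functoriality}

\begin{theorem}\label{TheoremFunctoriality}
Let $L\subset M$ be a closed exact Lagrangian, not necessarily connected. Suppose
that $\lambda$ vanishes on the class of each component of $L$. Then there is an
exact, $K$-linear, fully faithful functor $\Loc(L;K)\to\mathcal{S}_\lambda$.
\end{theorem}

\begin{proof}
By the theorem of Nadler and Shende, it suffices to show that both maps in (M3)
are null-homotopic. We may assume that $L$ is connected.

The map $S^1\simeq B\Pic(\Z_2)\to B\Pic(K)$ represents the class of $K[1]$ in
$\pi_0\Pic(K)$. This class is trivial, because $v$ gives $K[1]\simeq K$. So every
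map factoring through $B\Pic(\Z_2)$ is null-homotopic.

Give $L$ a cell structure with a single $n$-cell. Since $M$ is
$(n-1)$-connected, the inclusion is homotopic to a composite $L\to S^n\to M$ in
which the first map collapses the $(n-1)$-skeleton. The second map is an element
of $\pi_n(M)=H_n(M;\Z)$ whose reduction modulo $2$ is $[L]$. Its composite with
$\tau_\lambda$ therefore has class $\lambda[L]\,v^{n-2}=0$.
\end{proof}

\section{The vanishing theorem}\label{SectionVanishing}

The local calculation in this section is a twisted form of the quiver
descriptions of plumbings in \cite{Bezrukavnikov-Kapranov} and
\cite{Karabas-Lee}. We give the part that we need.

\subsection{Monodromy around a sphere}
The algebra $C_*(\Omega S^{n-1})$ is free on one generator of degree $n-2$. So a
local system on $S^{n-1}$ consists of a stalk $V$ and an endomorphism $s$ of
degree $n-2$, which we call its \emph{monodromy}. Its complex of sections is the
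fibre of $s\co V\to V[2-n]$.

On a simply connected space $Y$, a local system thus has a monodromy for each
class in $\pi_{n-1}(Y)$. The monodromy is additive in the class, because it is
the action of the corresponding spherical class in $H_{n-2}(\Omega Y)$. There
are no signs in characteristic $2$.

\subsection{Double points}

\begin{lemma}\label{LemmaDoublePoint}
Consider an untwisted microsheaf on a neighbourhood of a double point of $\sk$.
Let $V,V'$ be the stalks of the local systems which it induces on the two
punctured branches. There are natural maps $x\co V\to V'$ and $y\co V'\to V$,
with degrees adding up to $n-2$, such that the monodromies around the double
point are $yx$ on $V$ and $xy$ on $V'$. The microsheaf vanishes if $V$ and $V'$
do.
\end{lemma}

\begin{proof}
First work over $\Z_2$. The radial and canonical Liouville forms on
$\C^n=T^*\R^n$ differ by the differential of a function vanishing on both
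branches. So by (M1) the microsheaf is a sheaf on $\R^n$ which is locally
constant away from $0$. Such a sheaf consists of a local system $(V,s)$ on
$S^{n-1}$, a stalk $V_0$ at the origin, and a map from $V_0$ to the fibre of
$s$. Up to a shift, its microstalk along $T_0^*\R^n$ is $V'=\Cone(V_0\to V)$.

Lifting $V_0\to V$ to the fibre of $s$ is the same as factoring $s$ through the
canonical map $x\co V\to V'$. Hence the category is that of modules over the
path algebra of the graded quiver with two vertices and two opposite arrows
$x,y$, without relations, and $s=yx$. This also gives the last claim.

The monodromy $s'$ on the second branch is a natural endomorphism of the functor
$V'$, of degree $n-2$. By the Yoneda lemma the natural endomorphisms of $V'$
form the algebra $\Z_2[xy]$, so $s'$ is $xy$ or $0$. Multiplication by $i$ is a
symmetry of the local model which exchanges the branches. Since $s$ is a
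non-zero natural transformation, so is $s'$. Thus $s'=xy$.

Over $K$, apply this to the underlying microsheaf over $\Z_2$. The maps $x,y$
commute with the action of $K$ by naturality.
\end{proof}

\subsection{The preprojective relation}
For an arrow $a$ of $Q$, write $t(a)$ and $h(a)$ for its tail and head. The
deformed preprojective algebra $\Pi^\lambda$ of \cite{CBH} is generated over $k$
by orthogonal idempotents $e_i$ with sum $1$, and by arrows
$x_a\co t(a)\to h(a)$ and $y_a\co h(a)\to t(a)$. In characteristic $2$ its
relations are
\begin{equation}\label{EquationPreprojective}
\sum_{h(a)=i}x_ay_a+\sum_{t(a)=i}y_ax_a=\lambda_i e_i\qquad (i\in I).
\end{equation}

\begin{proposition}\label{PropositionRelation}
Let $V_i$ be the microstalk of an object of $\mathcal{S}_\lambda$ at a smooth
point of $\sk$ on $S_i$. Then $\bigoplus_i H(V_i)$ is a $\Pi^\lambda$-module, on
which $e_i$ acts as the projection to $H(V_i)$.
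\end{proposition}

\begin{proof}
Choose a small open disc $B_i\subset S_i$ away from the double points. The
complement $\sk^\circ$ of these discs is contractible. We may take
$\tau_\lambda|_{\sk}$ to be constant on $\sk^\circ$ and to represent
$\lambda_iv^{n-2}$ on $\overline{B}_i/\partial B_i$. So $\tau_\lambda$ is
trivialized on $\sk^\circ$ and on each disc. Along $\partial B_i$ the two
trivializations differ by an invertible local system $\mathcal{E}_i$ with
monodromy $\lambda_iv^{n-2}$.

The complement of the double points in $S_i$ is simply connected, because
$n\geq 3$. By (M3), untwisted microsheaves on it are local systems. Our object
therefore restricts to a local system with stalk $V_i$ on
$S_i\cap\sk^\circ$ minus the double points. This space is a punctured disc, and
the class of $\partial B_i$ in its homotopy group $\pi_{n-1}$ is the sum of the
small spheres around the punctures. By Lemma \ref{LemmaDoublePoint} there are
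maps $x_a,y_a$ such that the monodromy around $\partial B_i$ is the left-hand
side of \eqref{EquationPreprojective}.

On the other hand the object extends over $B_i$, where it is constant in the
other trivialization. By (M2) its restriction to $\partial B_i$ is a constant
local system tensored with $\mathcal{E}_i$ or its inverse. Its monodromy is thus
multiplication by $\lambda_iv^{n-2}$. Passing to homology and dividing by powers
of $v$ gives \eqref{EquationPreprojective}.
\end{proof}

\subsection{Generic and subgeneric twists}
The trace argument in the next lemma comes from \cite[\S 3]{Crawley-Boevey}.

\begin{lemma}\label{LemmaIdempotents}
If $e_j\neq 0$ in $\Pi^\lambda$, then there is a root $\alpha$ with
$\lambda(\alpha)=0$ whose $j$-th coordinate is non-zero.
\end{lemma}

\begin{proof}
Filter $\Pi^\lambda$ by path length. The associated graded algebra is a quotient
of the preprojective algebra $\Pi^0$, which is finite-dimensional for a Dynkin
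quiver over any field (see \cite{CBH}). So $\Pi^\lambda$ is finite-dimensional.

Regard $\Pi^\lambda$ as a representation of $Q$, using left multiplication by
the $x_a$. Since $e_j\Pi^\lambda\neq 0$, it has an indecomposable summand whose
dimension vector $\alpha$ has non-zero $j$-th coordinate. By Gabriel's theorem
$\alpha$ is a root. Let $p$ be a projection onto this summand which commutes
with all the $e_i$ and $x_a$. Then
$$
\tr(p\,x_ay_a)=\tr(x_a\,p\,y_a)=\tr(p\,y_ax_a).
$$
Compose \eqref{EquationPreprojective} with $p$, take traces and sum over $i$.
The terms on the left cancel in pairs, and the right-hand side gives
$\lambda(\alpha)$.
\end{proof}

\begin{theorem}\label{TheoremVanishing}
If $\lambda$ annihilates no root, then $\mathcal{S}_\lambda=0$. If the roots
annihilated by $\lambda$ are exactly $\pm\varepsilon_1$, then
$\mathcal{S}_\lambda\simeq\Loc(S^n;K)$.
\end{theorem}

\begin{proof}
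If $e_j=0$ in $\Pi^\lambda$, then by Proposition \ref{PropositionRelation} every
object of $\mathcal{S}_\lambda$ has $H(V_j)=0$, hence $V_j\simeq 0$. By Lemma
\ref{LemmaIdempotents} this holds for all $j$ in the first case, and for all
$j\neq 1$ in the second. By Lemma \ref{LemmaDoublePoint}, an object also
vanishes at each double point where both microstalks vanish.

So in the first case every object is zero. In the second case every object is
supported on $S_1$, that is
$\mathcal{S}_\lambda=\msh^{\tau_\lambda}_{S_1}(S_1)$. The twisting in (M3) is
trivial on $S_1$, because $\lambda_1=0$ and $S_1$ is simply connected.
\end{proof}

\section{Homology modulo two and the fundamental group}\label{SectionModTwo}

Throughout this section $L\subset M$ is a closed connected exact Lagrangian.

\subsection{Reduction to a single sphere}\label{SubsectionReduction}

\begin{proposition}\label{PropositionRoot}
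The class $[L]\in H_n(M;\Z_2)$ is the reduction of a root.
\end{proposition}

\begin{proof}
The field $k$ is infinite-dimensional over $\Z_2$. So we can choose $\lambda$
whose kernel is exactly the span of $[L]$, which a priori may be zero. By
Theorem \ref{TheoremFunctoriality}, $\mathcal{S}_\lambda\neq 0$. By Theorem
\ref{TheoremVanishing}, some root reduces to an element of this span. The
reduction is non-zero by Lemma \ref{LemmaRoots}, so it equals $[L]$.
\end{proof}

By Lemma \ref{LemmaRoots}, after applying an exact symplectomorphism we may
assume that $[L]=[S_1]$. Choose $\lambda$ with kernel spanned by $[S_1]$. By the
same lemma, the only roots it annihilates are $\pm\varepsilon_1$.

The algebra $C_*(\Omega S^n;K)$ is free on one generator of degree $n-1$.
Dividing the generator by $v^{n-1}$ identifies this algebra with $K[t]$, where
$t$ has degree zero. Theorems \ref{TheoremFunctoriality} and
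\ref{TheoremVanishing} therefore give an exact, $K$-linear, fully faithful
functor
\begin{equation}\label{EquationEmbedding}
\Phi\co\Loc(L;K)\to\Mod\,K[t].
\end{equation}

\subsection{Modules over $K[t]$}\label{SubsectionModules}
Write $[X,Y]$ for the space of morphisms in the homotopy category. For a
$K[t]$-module $X$, the homology $H(X)$ is a $k[t]$-module, so it has a free
resolution of length one. Realizing the resolution exhibits $X$ as the cone of a
map of free modules. It follows that $X$ is determined up to isomorphism by
$H(X)$, and that there is an exact sequence
\begin{equation}\label{EquationUCT}
0\to\mathrm{Ext}^1_{k[t]}(H(X),H(Y))\to[X,Y]\to\Hom_{k[t]}(H(X),H(Y))\to 0 .
\end{equation}

Since $K[t]$ is commutative, each $g\in k[t]$ acts on every module, naturally in
the module. Let $C(g)$ be the cone of $g\co K[t]\to K[t]$. For an endomorphism
$g$ of a vector space $P$, put
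$$
\delta(g,P)=\dim\ker g+\dim\mathrm{coker}\,g\in\{0,1,2,\ldots,\infty\}.
$$
The long exact sequences and periodicity give
\begin{equation}\label{EquationDefect}
\dim\,[C(g),Y]=\dim H(\Cone(g\co Y\to Y))=\delta(g,H(Y)).
\end{equation}

\subsection{Two local systems}\label{SubsectionTwoSystems}
Let $K_L$ be the constant local system. Let $F$ be the local system of chains on
the fibres of the path fibration of $L$. It has stalk $C_*(\Omega L;K)$, and it
corepresents the stalk at the base point. Let
$$
A=\bigoplus_{i\geq 0}H_i(\Omega L;k)
$$
be the Pontryagin algebra. With a suitable convention for the order of
composition,
$$
[K_L,K_L]=H^*(L;k),\qquad [F,F]=A,\qquad [F,K_L]=k,\qquad [K_L,F]=k .
$$
In the third identity $A$ acts through its augmentation $\epsilon\co A\to k$.
The fourth is Poincar\'e duality in characteristic $2$. Indeed the cohomology of
$L$ with coefficients in $F$ is a shift of its homology with coefficients in
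$F$, and this is the homology of the contractible path space.

\subsection{The homology of $L$}

\begin{theorem}\label{TheoremModTwoSphere}
There is $c\in k$ such that $\Phi(K_L)\simeq C(t-c)$. In particular
$H^*(L;\Z_2)\cong H^*(S^n;\Z_2)$.
\end{theorem}

\begin{proof}
Put $N=H(\Phi(K_L))$, which is non-zero. By \eqref{EquationUCT}, the algebra
$\End_{k[t]}(N)$ is a quotient of $H^*(L;k)$. So it is finite-dimensional and
local. Hence there is $c\in k$ such that $u=t-c$ acts nilpotently on $N$. A
$k[t]$-module killed by a power of $u$ is a direct sum of cyclic modules. There
is only one summand, because the endomorphism algebra is local. Thus
$N\cong k[t]/(u^j)$ for some $j\geq 1$, and $\Phi(K_L)\simeq C(u^j)$.

Put $P=H(\Phi(F))$. By \eqref{EquationDefect} and full faithfulness,
$$
\delta(u^j,P)=\dim\,[K_L,F]=1 .
$$
So $u^j$ is injective or surjective on $P$, and the same is then true of $u$.
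For an injective or surjective map, $\delta(u^j,P)=j\,\delta(u,P)$. Therefore
$j=1$.

Finally $\dim H^*(L;k)=\dim\,[C(u),C(u)]=\delta(u,k[t]/(u))=2$.
\end{proof}

\subsection{The fundamental group of $L$}
By full faithfulness, the action of $u=t-c$ on $\Phi(F)$ comes from an element
of $[F,F]=A$. We also call it $u$. It need not be homogeneous, but it is central
by naturality.

\begin{lemma}\label{LemmaCentral}
We have $\delta(u,A)=1$ and $\epsilon(u)=0$.
\end{lemma}

\begin{proof}
We have seen that $\delta(u,P)=1$. So by \eqref{EquationDefect}, the cone of $u$
on $\Phi(F)$ has one-dimensional homology, on which $u$ acts nilpotently. This
cone is thus isomorphic to $C(u)\simeq\Phi(K_L)$. By full faithfulness,
$\Cone(u\co F\to F)\simeq K_L$. Taking the homology of the stalk gives
$\delta(u,A)=1$.

The scalar $\epsilon(u)$ is the action of $u$ on $[F,K_L]$. By naturality we may
compute it by letting $u$ act on $\Phi(K_L)\simeq C(u)$, where it is
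null-homotopic.
\end{proof}

\begin{theorem}\label{TheoremFinite}
The group $\pi=\pi_1(L)$ is finite.
\end{theorem}

\begin{proof}
Projection to degree zero is a surjective algebra map $A\to k[\pi]$. The image
$u_0$ of $u$ is central. By Lemma \ref{LemmaCentral} it lies in the augmentation
ideal, and $k[\pi]/(u_0)$ has dimension at most one. So $u_0$ generates the
augmentation ideal.

Let $\Delta\subset\pi$ be the normal subgroup of elements having finitely many
conjugates. Being central, $u_0$ is supported in $\Delta$. Its image in
$k[\pi/\Delta]$ is therefore $\epsilon(u)=0$. Hence the whole augmentation ideal
maps to zero in $k[\pi/\Delta]$, which means that $\pi=\Delta$.

Since $\pi$ is finitely generated, its centre is a finite intersection of
centralizers, each of finite index. By Schur's theorem the commutator subgroup
of $\pi$ is then finite. The abelianization is finite too, because
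$H^1(L;\Z_2)=0$ by Theorem \ref{TheoremModTwoSphere}.
\end{proof}

\section{Graded theory}\label{SectionGraded}

In this section there is no twisting, and $\mathbb{K}$ is an algebraically
closed field of any characteristic.

\subsection{Lagrangians as modules}\label{SubsectionGinzburg}
Let $D_1,\ldots,D_r\subset M$ be cotangent fibres of the spheres $S_i$. They
generate the wrapped Fukaya category of $M$ \cite{CDGG,GPS}. Their endomorphism
algebra over $\mathbb{K}$ is the $n$-Calabi--Yau Ginzburg dg algebra $\Gamma$ of
$Q$ (see \cite{Ekholm-Lekili,Lekili-Ueda}, and \cite{Karabas-Lee} for arbitrary
coefficients). By Abouzaid's criterion \cite{Abouzaid1,Abouzaid2}, they still
split-generate when closed Lagrangians are allowed to carry local systems of
finite rank.

Let $\mathcal{T}$ be the derived category of $\Gamma$-modules with
finite-dimensional total cohomology. It has a standard bounded t-structure,
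whose heart is the category of finite-dimensional representations of $Q$. So the
Euler characteristics at the vertices identify $K_0(\mathcal{T})$ with $\Z^I$.

Suppose that $L$ is a closed exact spin Lagrangian with vanishing Maslov class,
and fix a grading. A finite-dimensional representation $\rho$ of $\pi_1(L)$ over
$\mathbb{K}$ defines the object
$$
V_\rho=\bigoplus_i CF^*(D_i,(L,\rho))\in\mathcal{T}.
$$
By split-generation and by counting generators,
\begin{equation}\label{EquationFloer}
\Hom^*_{\mathcal{T}}(V_\rho,V_\sigma)\cong H^*(L;\Hom(\rho,\sigma)),\qquad
[V_\rho]=(\dim\rho)\,[V_{1}]\in K_0(\mathcal{T}),
\end{equation}
where $1$ denotes the trivial representation.

\subsection{Tilting}
Given a heart $\mathcal{H}$ and a torsion pair $(T,T^\perp)$ in it, the
\emph{tilt} is the heart $\mathcal{H}'=\langle T^\perp[1],T\rangle$. In
$\mathcal{H}'$ the subcategory $T$ is a torsion-free class. Call a heart
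\emph{reachable} if it is obtained from the standard heart by a finite sequence
of tilts at simple objects and their inverses. An object is \emph{spherical} if
its graded endomorphism algebra is $H^*(S^n;\mathbb{K})$.

\begin{theorem*}[King--Qiu {\cite[\S 8]{King-Qiu}}, Qiu--Woolf
{\cite[\S 5]{Qiu-Woolf}}; see also \cite{AMY}]
For a Dynkin quiver, every reachable heart in $\mathcal{T}$ has finite length
and finitely many torsion classes. Its simple objects are spherical, and all its
tilts are reachable.
\end{theorem*}

The next proposition is the argument of Hara and Wemyss \cite{Hara-Wemyss},
applied to $\mathcal{T}$. Its second step is standard in the theory of
semibricks \cite{Asai}.

\begin{proposition}\label{PropositionTilting}
Let $V_1,\ldots,V_m\in\mathcal{T}$. Suppose that $\Hom^{d}(V_p,V_q)=0$ for all
$d<0$, and that $\Hom^0(V_p,V_q)$ is $\mathbb{K}$ for $p=q$ and zero otherwise.
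Then the $V_p$ are spherical, and their classes in $K_0(\mathcal{T})$ are
linearly independent.
\end{proposition}

\begin{proof}
Put $V=\bigoplus V_p$. We first move $V$ into a heart. Let $a\leq b$ be the
lowest and highest degrees in which $V$ has cohomology with respect to a
reachable heart $\mathcal{H}$. If $a<b$, then
$$
\Hom(H^bV,H^aV)\cong\Hom(V,V[a-b])=0 .
$$
So if $T$ is the smallest torsion class containing $H^bV$, then
$H^aV\in T^\perp$. With respect to the tilt at $T$, the cohomology of $V$ lies
in degrees $a+1,\ldots,b$. After finitely many such steps and a shift of $V$, we
may assume that $V\in\mathcal{H}$.

Now let $T\subset\mathcal{H}$ be the smallest torsion class containing $V$. Each
$X\in T$ has a filtration $0=X_0\subset\cdots\subset X_l=X$ whose factors are
quotients of the $V_p$. We claim that a non-zero map $g\co X\to V_q$ is
surjective, with kernel in $T$.

Take the first $i$ with $g(X_i)\neq 0$. The composite
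$V_p\twoheadrightarrow X_i/X_{i-1}\to V_q$ is non-zero, so it is an isomorphism
by hypothesis. Thus $g$ identifies $X_i/X_{i-1}$ with $V_q$. So $g$ is
surjective, and $\ker g$ is an extension of $X/X_i$ by $X_{i-1}$. This proves
the claim.

Let $\mathcal{H}'$ be the tilt at $T$, and let $g\co X\to V_q$ be a non-zero
subobject in $\mathcal{H}'$. Then $X\in T$, because $T$ is a torsion-free class
in $\mathcal{H}'$. By the claim, the cone of $g$ is $(\ker g)[1]$ with
$\ker g\in T$. This cone lies in $\mathcal{H}'$, so $\ker g\in T^\perp$ as well,
and $\ker g=0$.

Hence the $V_q$ are pairwise non-isomorphic simple objects of the reachable
heart $\mathcal{H}'$. They are spherical by the theorem above. Their classes are
independent, because the simple objects of a heart of finite length form a basis
of $K_0$.
\end{proof}

\section{Proof of the Main Theorem}\label{SectionProofMain}

\begin{theorem}\label{TheoremMain}
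Every closed connected exact Lagrangian $L\subset M$ is homotopy equivalent to
$S^n$, and $[L]\in H_n(M;\Z_2)$ is the reduction of a root.
\end{theorem}

\begin{proof}
The second statement is Proposition \ref{PropositionRoot}. By Theorem
\ref{TheoremModTwoSphere} and since $n\geq 3$, the groups $H^1(L;\Z_2)$ and
$H^2(L;\Z_2)$ vanish. So $L$ is orientable and spin. Moreover $H^1(L;\Z)=0$, so
the Maslov class vanishes and (\ref{SubsectionGinzburg}) applies.

Take $\mathbb{K}=\C$. By Theorem \ref{TheoremFinite} the group $\pi_1(L)$ is
finite. Let $\rho$ run over its irreducible representations. By
\eqref{EquationFloer} and Schur's lemma, the objects $V_\rho$ satisfy the
hypotheses of Proposition \ref{PropositionTilting}. So their classes are
linearly independent. But by \eqref{EquationFloer} these classes are all
multiples of $[V_1]$. Hence there is only one irreducible representation, and
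$L$ is simply connected.

Now let $\mathbb{K}$ be any algebraically closed field, and apply Proposition
\ref{PropositionTilting} to the object of the trivial local system. This gives
$H^*(L;\mathbb{K})\cong H^*(S^n;\mathbb{K})$. As the characteristic is
arbitrary, $L$ is an integral homology sphere. Being simply connected, it is a
homotopy sphere.
\end{proof}

\begin{remark*}
The Dynkin condition enters the twisted theory through the finite-dimensionality
of $\Pi^\lambda$ in Lemma \ref{LemmaIdempotents}, and through the positivity of
the Cartan form in Lemma \ref{LemmaRoots}. Characteristic $2$ is used twice. It
allows an invertible variable of odd degree, and it removes the orientation and
spin obstructions on $L$ before anything is known about $L$.
\end{remark*}

\section{Proof of the Corollaries}\label{SectionProofCorollaries}

\subsection{Proof of the Main Corollary}
For a simple singularity the statement is Theorem \ref{TheoremMain} when
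$n\geq 3$, and Ritter's theorem \cite{Ritter2} when $n=2$. The Milnor fibre of
any other isolated hypersurface singularity with $n\geq 2$ contains an exact
Lagrangian $S^1\times S^{n-1}$, by Keating \cite{Keating}. \qed

\subsection{Disjoint Lagrangians}

\begin{theorem}
Let $L,L'\subset M$ be disjoint closed connected exact Lagrangians. Then $[L]$
and $[L']$ are the reductions of orthogonal roots. In particular
$[L]\neq[L']$, and $M$ contains at most $r$ pairwise disjoint closed exact
Lagrangians.
\end{theorem}

\begin{proof}
Suppose that $[L]=[L']$. As in (\ref{SubsectionReduction}) we may assume that
both classes equal $[S_1]$. Theorem \ref{TheoremFunctoriality}, applied to
$L\sqcup L'$, gives a fully faithful functor
$$
\Phi\co\Loc(L;K)\times\Loc(L';K)\to\Mod\,K[t].
$$
Section \ref{SectionModTwo} applies to each factor. Denote by $c'$, $F'$ and
$A'$ the data belonging to $L'$. The two factors are orthogonal, so
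$$
[C(t-c),\Phi(F')]=[K_L,F']=0 .
$$
By \eqref{EquationDefect}, $t-c$ acts invertibly on $\Phi(F')$. So it defines a
unit of $A'$.

By Theorem \ref{TheoremMain}, $A'\cong H_*(\Omega S^n;k)$ is a polynomial algebra
in one variable, whose units are the scalars. Thus $t-c'$ is also a scalar in
$A'$, and $\delta(t-c',A')$ is $0$ or $\infty$. This contradicts Lemma
\ref{LemmaCentral}.

So $[L]$ and $[L']$ are the reductions of roots $\alpha,\alpha'$ with
$\alpha\neq\pm\alpha'$, and therefore $|(\alpha,\alpha')|\leq 1$. Since $L$ and
$L'$ are disjoint, $(\alpha,\alpha')$ is even. Hence it is zero. Mutually
orthogonal roots are linearly independent, which gives the bound.
\end{proof}

In type $A_r$ there are at most $\lceil r/2\rceil$ mutually orthogonal roots. The
resulting bound on disjoint Lagrangians is attained by the spheres
$S_1,S_3,S_5,\ldots$

\end{document}
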